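# Connectivity 2a+1 forces large K_{a,k} minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all positive integers a and k, every sufficiently large (2a+1)-connected graph has a K_{a,k} minor. The connectivity 2a+1 is best possible. The best previous general bound was 31(a+1)/2.

## 1. Introduction

Graphs are finite and simple. Let c(a) be the least integer c such that, for every k, all sufficiently large c-connected graphs have a K_{a,k} minor.

Böhme, Maharry and Mohar [1] initiated the study of this threshold. They showed that c(a) ≥ 2a+1 and conjectured that c(4) = 9. They also proved that connectivity 7 suffices for a = 3 in graphs of bounded tree-width.

Böhme, Kawarabayashi, Maharry and Mohar [2] proved that c(a) ≤ 31(a+1)/2; see also Fröhlich and Müller [7]. More precisely, they showed that connectivity 3a+2 together with minimum degree 31(a+1)/2 − 3 suffices. The same authors announced that c(3) = 7. To my knowledge, no better general bound has appeared, and c(a) was not known for any a ≥ 4.

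We show that the lower bound is exact for every a.

**Theorem 1.** *For all positive integers a and k there is N such that every (2a+1)-connected graph with at least N vertices has a K_{a,k} minor. Thus c(a) = 2a+1.*

In particular, every sufficiently large (2t−1)-connected graph has a K_t minor. For clique minors Norin and Thomas announced a stronger result, whose general proof has not appeared; see [5] for its status and the case t = 7.

**Sharpness.** The a-th power of a long cycle is 2a-connected. Suppose it has a K_{a,k} minor with k large in terms of a. Call the a branch sets on one side big and the others small. We can choose a+1 disjoint blocks of a consecutive vertices, each meeting a small set, so that each arc between consecutive blocks contains a whole small set. Every big set misses at most one block. Hence some block meets all a big sets and a small set, which is impossible.

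**Method.** The proof resembles in outline an argument of Norin and Thomas [9, (3.1) and (4.2)]. They reroute a subdivision extremally and show that, under suitable connectivity, if no rerouting produces a jump or a cross, then the graph is locally planar.

We work with a system of disjoint paths. A graph M records which paths can be joined after rerouting, so the non-edges of M are the forbidden jumps. Crosses turn out to be possible only between twins of M. Local planarity may now fail, but an Euler-type inequality survives (Proposition 6). It yields a vertex set with at most 2a neighbours unless M already allows us to build the minor.

Auxiliary graphs of this kind, their invariance under rerouting, and pebble games on them come from [1, 6, 8]. Counting edges by peeling off paths is in the spirit of Du, Li, Xie and Yu [4]. Sections 2–5 are elementary. The structure theorems we use are stated in Section 6.

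We write N(X) for the set of neighbours of X outside X, and N[X] = X ∪ N(X).

## 2. Networks

Let 𝒫 be a set of disjoint paths in a graph. A *cell* of 𝒫 is a nonempty vertex set F, together with a subpath P_F of each P ∈ 𝒫, such that:

- F ∩ V(P) is the interior of P_F;
- every neighbour of F is an end of some P_F.

Paths and subpaths may be single vertices.

A *network of order t* is a graph U with two disjoint t-sets L, R of vertices that are joined by t disjoint paths. Such a set of paths, directed from L to R, is a *linkage*. The vertices outside L ∪ R are *inner*, and I(U) is the set of them. The network is *trim* if every vertex lies on some linkage.

Write **u ≺ u′** if U has t+1 disjoint paths from L ∪ {u′} to R ∪ {u} in which u′ is not joined to u. Equivalently, adding a new path from u to u′ creates a linkage that traverses it in this direction. For example, u ≺ u′ if u precedes u′ on a path of a linkage. Two vertices are *comparable* if the relation holds in some order. We do not assume that ≺ is transitive or antisymmetric.

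A *cut* is a separation (A,B) of U of order t with L ⊆ A and R ⊆ B. Each path of a linkage meets A ∩ B exactly once. Write (A,B) ≤ (A′,B′) if A ⊆ A′ and B ⊇ B′. By submodularity, the cuts form a lattice with meet (A∩A′, B∪B′) and join (A∪A′, B∩B′).

**Lemma 2.** *A network U of order t satisfies one of the following.*

*(a) Every linkage covers V(U), and the degrees of the inner vertices sum to at most 2(2t−1)|I(U)|.*

*(b) There is a set F ⊆ I(U), called a pocket, that is a cell of every linkage and has this property: for all u,u′ ∈ F, possibly equal, there are t+1 disjoint paths from L ∪ {u′} to R ∪ {u}.*

Thus a pocket has at most 2t neighbours. For u,u′ in a pocket, either u ≺ u′ or some u′–u path is disjoint from a linkage.

*Proof.* Take a maximal chain of cuts (A_0,B_0) < … < (A_s,B_s), from (L,V(U)) to (V(U),R). Put S_h = A_h ∩ B_h and F_h = V(U) ∖ (A_h ∪ B_{h+1}).

Suppose some F = F_h is nonempty. It is a cell of every linkage, with the subpaths running from S_h to S_{h+1}. If the paths in (b) do not exist, Menger's theorem gives a cut (A,B) with u′ ∈ A and u ∈ B. Then

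((A∪A_h) ∩ A_{h+1}, (B∩B_h) ∪ B_{h+1})

is a cut strictly between two consecutive members of the chain, a contradiction.

Now suppose every F_h is empty. Then the sets S_h cover V(U), and hence so does every linkage. Let h(v) be the last index with v ∈ B_{h(v)}. Call a neighbour u of v *forward* if h(u) ≥ h(v). If v is inner and h = h(v), then v and its forward neighbours lie in B_h ∩ A_{h+1} = S_h ∪ S_{h+1}. So v has at most 2t−1 forward neighbours. Define backward neighbours symmetrically, using the sets A_h.

An edge with two inner ends is forward at some end and backward at some end. An edge with exactly one inner end is forward or backward at that end. This gives the bound in (a). ∎

**Lemma 3.** *Let F ⊆ I(U). If some linkage meets F and some linkage avoids F, then two vertices of N(F) are comparable in U−F.*

*Proof.* A *broken linkage of defect r* consists of t+r disjoint directed paths in U−F: t−r from L to R, r from L to N(F), and r from N(F) to R. We need one of defect 1.

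Truncating a linkage that meets F gives a broken linkage of positive defect. Choose one, ℬ, of least positive defect r. Then choose a linkage 𝒫 of U−F with as few arcs outside ℬ as possible. Suppose r ≥ 2.

Encode these systems as matchings between copies v⁺ (v ∉ R) and v⁻ (v ∉ L) of the vertices of U−F. An arc uv is encoded as u⁺v⁻, and an unused vertex v as v⁺v⁻. Then 𝒫 is a perfect matching. The matching ℬ misses x⁺ for its r last vertices x ∉ R, and y⁻ for its r first vertices y ∉ L.

The symmetric difference therefore contains r disjoint augmenting paths for ℬ. Each of them contains an edge encoding an arc of 𝒫. Indeed, starting from y⁻, it follows the ℬ-path from y until it uses such an edge, and it must use one on reaching R.

Augment ℬ along just one of these paths. In the resulting system, discard the cycles and the paths that neither start in L nor end in R. What remains is a broken linkage of defect less than r, and hence a linkage. It has fewer arcs outside ℬ than 𝒫 has, a contradiction. ∎

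**Lemma 4.** *Any set X of t+1 vertices in a trim network of order t contains two comparable vertices.*

*Proof.* Fix a linkage 𝒫. If there are t+1 disjoint X–V(𝒫) paths, two end on the same path of 𝒫, and their first vertices are comparable.

Otherwise Menger's theorem gives a set C of at most t vertices separating X from V(𝒫), and |C| disjoint X–C paths. Let F be the union of the components of U−C that meet X. This set is nonempty and avoids 𝒫. By trimness and Lemma 3, two vertices of C are comparable in U−F. Extending along the corresponding X–C paths shows that two vertices of X are comparable. ∎

## 3. An Euler-type inequality

Let a network U be an induced subgraph of a larger graph. A *guide* is a linearly ordered set Q of vertices outside U. A *cross* consists of q < q′ in Q and u ≺ u′ in U such that uq′ and u′q are edges. The guide is *parallel* to U if there is no cross.

An *ear* for Q is a path in U, disjoint from some linkage, whose first and last vertices are adjacent to q and q′ respectively, for some q < q′ in Q. To *transfer* the ear, delete it from U and insert its vertices into Q, in order, immediately after q.

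**Lemma 5.** *A parallel guide remains parallel after a transfer.*

*Proof.* Suppose x < x′ and u ≺ u′ form a cross after the transfer. If x′ is on the ear, prolong the path ending at u through x′ to the last vertex of the ear, and replace x′ by q′. If x is on the ear, prolong the path starting at u′ backwards through x to the first vertex of the ear, and replace x by q. The prolongations are disjoint because x < x′. This gives a cross before the transfer. ∎

**Proposition 6.** *Let t,j ≥ 1. Consider a graph whose vertex set is partitioned into a trim network U of order t and parallel guides Q_1,…,Q_j, some possibly empty. Assume:*

*(A) every nonempty subset of I(U) has at least 2t+j+2 neighbours in the whole graph;*

*(B) no connected subgraph of U that is disjoint from some linkage has a neighbour in every guide.*

*Let ρ(v) be the number of guides containing a neighbour of v. Then*

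$$\sum_{v\in I(U)}\bigl(\deg_U(v)+2\rho(v)\bigr)\le 2(j+2t-1)\,|I(U)|.\tag{1}$$

*Proof.* We use induction on |V(U)|. If Lemma 2(a) holds, then (1) is immediate. Otherwise U has a pocket. By (A), the pocket has two neighbours in one guide. Since that guide is parallel, there is an ear.

Among all ears, choose one maximizing the set of vertices that lie on linkages avoiding it. Let U′ be the trim network induced on that set, and put E = V(U) ∖ V(U′). By maximality,

> (∗) a linkage that avoids an ear contained in E avoids all of E.

**Step 1.** *Let B ⊆ E, let u ≺ u′ in U−B, and let q < q′ lie in one guide. Then there do not exist two disjoint paths from {u,q} to {u′,q′} with nonempty interiors in B.*

If such paths join u to u′ and q to q′, we obtain a linkage that meets E and avoids an ear in E, contrary to (∗). If they join u to q′ and q to u′, then their vertices next to q′ and q form a cross with q,q′.

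**Step 2.** *Let B ⊆ E be connected, with |N_U(B)| ≤ b ≤ 2t+1. Then some single vertex of B is an ear, and at most b|B| edges of U have an end in B.*

By (A), B has two neighbours q < q′ in one guide. This settles the case |B| = 1.

In general, Lemma 3 gives u,u′ ∈ N_U(B) with u ≺ u′ in U−B. Consider the graph on B ∪ {u,q,u′,q′}, keeping only the edges with an end in B. By Step 1 and Menger's theorem, one vertex c separates {u,q} from {u′,q′} in it. Since B is connected and adjacent to all four vertices, c ∈ B.

No component of B−c is adjacent to both u and u′, so each component has at most b neighbours in U. Apply induction on |B| to these components. At most b further edges join c to N_U(B).

**Step 3.** *There is an ear P in E that is an induced path, such that every component of U[E]−P has at most one neighbour on P.*

If a single vertex of E is an ear, take it. Suppose there is none. Take an ear in E with attachments q < q′. Consider the network of order one on E ∪ {q,q′} from q to q′, omitting the edge qq′ if present. If every linkage covers this network, then U[E] is an induced path, and we take it as P.

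Otherwise this network has a pocket F. A component B of F has at most two neighbours in E. By Step 2 it has at least 2t+2 neighbours in U, and hence at least t+1 in U′. By Lemma 4, two of these satisfy u ≺ u′ in U′. Apply the pocket property to neighbours of u and u′ in F. This gives two disjoint paths from {u,q} to {u′,q′} through E, contrary to Step 1.

**Step 4: transferring E.** Every component B of U[E]−P has at most t neighbours in U′. Otherwise Lemma 4 would give a linkage through B avoiding P, contrary to (∗). Thus |N_U(B)| ≤ t+1 ≤ 2t, and by Step 2,

$$\text{at most }2t\,|E\setminus V(P)|\text{ edges of }U\text{ have an end in }E\setminus V(P).\tag{2}$$

Transfer P to its guide Q. As long as part of E remains, a component of that part has at most t neighbours in U′. By (A), it has two neighbours in one of the enlarged guides, so it contains an ear. Transfer this ear, and continue until only U′ remains.

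The enlarged guides are parallel to U′ by Lemma 5, and (A) still holds. Condition (B) also holds, since every transferred vertex is joined through E to the original part of its guide. So (1) holds for U′ by induction.

**Step 5: comparing the sums.** Let r = |V(P)|. Call an inner vertex of U′ *new* if it has a neighbour on P but none in the original Q. The value of ρ increases at every new vertex.

In the ordered set Q ∪ V(P), consider the r+1 gaps immediately before, between and after the vertices of P. A vertex of U′ *spans* a gap if it has a neighbour in this ordered set on each side of the gap. For this purpose, vertices of L count as having a neighbour before every gap, and vertices of R as having one after every gap.

Two comparable vertices spanning the same gap would give a cross. So, by Lemma 4, each gap is spanned by at most t vertices. A vertex with d ≥ 1 neighbours on P spans at least d−1 gaps, and at least d unless it is new. Therefore

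$$e(P,U')-\#\{\text{new vertices}\}\le t(r+1).\tag{3}$$

By (B), ρ(v) ≤ j−1 for every v ∈ E. Using (2) and (3), the left side of (1) for U exceeds that for U′ by at most

$$2\bigl[(j-1)|E|+2t(|E|-r)+(r-1)+t(r+1)\bigr].$$

Since r−1+t(r+1) ≤ 2tr, this is at most 2(j+2t−1)|E|. This proves (1). ∎

## 4. The local theorem

A *window* is a graph H with disjoint paths P_1,…,P_m, where P_i runs from l_i to r_i. The index i and its path are *static* if l_i = r_i, and *moving* otherwise. Vertices other than the l_i and r_i are *inner*.

A *routing* consists of disjoint paths P′_i from l_i to r_{π(i)}, for a permutation π. Necessarily π fixes the static indices. A graph M on {1,…,m} *controls* H if, for every routing:

- π is an automorphism of M;
- ii′ ∈ E(M) whenever distinct paths P′_i and P′_{i′} are joined by a path with no other vertex in the routing.

Control is preserved if we replace the P_i by any routing and rename the r_i accordingly. Two distinct indices are *twins* if they have the same closed neighbourhood in M. Neighbourhoods of indices are always taken in M.

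**Theorem 7.** *Let M control a window H that has an inner vertex. Suppose every nonempty set of inner vertices has at least 2a+1 neighbours. Then one of the following holds:*

*(i) some moving index has degree at least a in M;*

*(ii) there is a connected set A of moving indices, each with a twin in A, such that |N[A]| ≥ a+2;*

*(iii) some connected set of inner vertices has all its neighbours on static paths.*

*Proof.* Take a counterexample with as few moving indices as possible.

Partition the moving indices into *classes* of twins, and let each static index be a class by itself. Between two classes, M has either all edges or none. Call a moving class T *light* if

|N[T]| + |T| ≤ a+1, with strict inequality when N[T] is a clique.

The other moving classes are *heavy*. An index is light or heavy according to its class. The permutation of any routing permutes the classes and preserves lightness.

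**Step 1: there is a light class.** Let F be a component of the subgraph induced by the inner vertices. Since (iii) fails, some moving path meets N[F]. The indices of all such paths lie in one component A of the subgraph of M induced by the moving indices. Static neighbours of F have their indices in N(A). Hence

$$2|A|+|N(A)|\ge 2a+1,\qquad\text{and so}\qquad |N[A]|\ge a+1.\tag{4}$$

Suppose no class in A is light. If {z} is a class in A, then N[z] is a clique of size a, because (i) fails. By (4) and the connectivity of A, some index in A ∩ N[z] has a neighbour outside N[z]. This gives (i).

Thus every index of A has a twin in A. Since (ii) fails, |N[A]| = a+1, and (4) gives |N(A)| ≤ 1. If A is a clique, then (i) holds. Otherwise A contains nonadjacent classes T,T′ with |T| ≤ |T′|. As T is not light, N[T] is a clique equal to N[A] ∖ T′. Some index of A ∖ T′ is adjacent to T′, and this index has degree a. So (i) holds, a contradiction.

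**Step 2: extremal rerouting.** A *rail* for i is a linearly ordered set of vertices from l_i to r_i, with all other elements inner. We require every element except the first to have an earlier neighbour, and every element except the last to have a later neighbour. Each vertex of a rail lies on an l_i–r_i path within it. If u < u′, the rail contains disjoint paths from l_i to u and from u′ to r_i.

Choose disjoint rails for the light indices. Let W be obtained from H by deleting these rails and the static vertices. We require W to be a network between the left and right ends of the heavy paths. Subject to this, make the union of the rails maximal. The original paths show that such a choice exists.

Each light rail is parallel to W, since a cross would give a routing that sends a light index to a heavy one.

Suppose W has a pocket F. Then F has at most one neighbour in each light rail. Otherwise there would be an ear, and transferring it would enlarge that rail. Choose a vertex v_i in each light rail, taking the neighbour of F if there is one. Replace the P_i by a routing consisting of a linkage of W, paths through the v_i in their rails, and the static paths.

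Now F is a cell of this routing, with subpath v_i for each light index i. The cell and its subpaths induce a window H′ with set of inner vertices F. It has fewer moving indices than H, by Step 1. Every routing of H′ extends to a routing of H with the same permutation, using no further vertex of H′. Thus M controls H′, and the theorem holds for H′.

Outcomes (i) and (ii) for H′ imply the same for H. In outcome (iii), the connected set avoids all the paths and has neighbours on at least 2a+1 of them. Their indices are pairwise adjacent in M. Since (i) fails, they are all static in H, so (iii) holds for H. Each case is a contradiction.

Hence W has no pocket, and **every linkage of W covers W**. Fix one, rename the r_i accordingly, and use its paths as the rails of the heavy indices. Regard each static vertex as a rail. The rails now partition V(H), and an edge between two rails implies that their indices are adjacent in M. For a moving class T, let U_T be the trim network induced by its rails.

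**Step 3: a test set for each vertex.** Let T be heavy and let v ∈ I(U_T). Let (A,B) be the greatest cut of U_T with v ∉ A, and (A′,B′) the least cut with v ∉ B′. Put

Z(v) = V(U_T) ∖ (A ∪ B′).

This set contains v, consists of inner vertices, and has at most 2|T| neighbours in U_T. For all other vertices v of H, put Z(v) = {v}.

We claim:

$$\text{if }v<v'\text{ on a rail of }U_T,\ z\in Z(v)\text{ and }z'\in Z(v'),\text{ then }z\prec z'\text{ in }U_T.\tag{5}$$

This is clear when T is light. Let T be heavy. By the definition of Z, a cut (A,B) with z′ ∈ A and z ∈ B would have v′ ∈ A and v ∈ B. That is impossible, since v precedes v′ on a path of a linkage. So Menger's theorem gives |T|+1 disjoint paths from L ∪ {z′} to R ∪ {z}. They do not join z′ to z, because every linkage covers U_T. This proves (5).

For vertices u,v on rails of different classes, call uv a *link* if an edge of H joins Z(u) to Z(v). Links from U_T go only to rails with indices in N(T).

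**Step 4: links do not cross.** *Let T,T′ be distinct moving classes, and let q < q′ on a rail of T′. Let u,u′ ∈ V(U_T), where either u < u′ on a rail, or T is light and u ≺ u′. Then uq′ and u′q are not both links.*

Suppose they are. By (5), there are z ≺ z′ in U_T and y ≺ y′ in U_{T′} such that zy′ and z′y are edges of H. These give a routing that sends exactly one index of T into T′, sends exactly one index of T′ into T, and fixes all indices outside T ∪ T′.

Since this permutation permutes the classes, |T| = |T′| = 1. It is then an automorphism of M that transposes two adjacent indices. So they are twins, a contradiction.

**Step 5: counting.** Let I be the set of inner vertices of H. For v ∈ I, let λ(v) be the number of links at v, and let ρ(v) be the number of rails these links reach. We claim that

$$\sum_{v\in I}\lambda(v)\le 2\sum_{v\in I}\rho(v).\tag{6}$$

Consider the links between two moving rails, ordered at each vertex by their other ends. By Step 4, a link with two inner ends is the first link at one of its ends, and the last link at one of its ends. A link with exactly one inner end is first or last at that end. This proves the required bound for this pair of rails. A vertex has at most one link to any static rail. Summing gives (6).

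For v ∈ I(U_T), let b(v) be the number of neighbours of Z(v) in U_T. Every other neighbour of Z(v) is linked to v. Therefore

$$2a+1\le |N_H(Z(v))|\le b(v)+\lambda(v).\tag{7}$$

We finally show that every moving class T satisfies

$$\sum_{v\in I(U_T)}\bigl(b(v)+2\rho(v)\bigr)\le 2a\,|I(U_T)|.\tag{8}$$

If T is heavy, each term is at most 2|T| + 2|N(T)| ≤ 2a, because (i) fails.

Let T be light, so that b(v) is the degree of v in U_T. Apply Proposition 6 to U_T with t = |T|. The guides are the rails indexed by N(T), and the edges from U_T to the guides are the links. If N[T] is a clique, add one empty guide. The number j of guides is positive, and lightness gives j+2t−1 ≤ a.

The guides are parallel by Step 4. Condition (A) holds because a ≥ j+2t−1 ≥ 2, so 2a+1 ≥ a+3 ≥ 2t+j+2. Condition (B) is trivial if there is an empty guide. Otherwise N(T) contains two nonadjacent indices. A connected subgraph avoiding a linkage and linked to both their rails would make their classes adjacent in M, which is impossible. Hence (B) holds, and (1) gives (8).

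Together, (6), (7) and (8) give (2a+1)|I| ≤ 2a|I|. This contradicts I ≠ ∅. ∎

## 5. Many cells give the minor

Two cells are *disjoint* if their vertex sets are disjoint and their subpaths share no edge. A cell is *thick* if each of its nonempty subsets has at least 2a+1 neighbours.

**Theorem 8.** *For all a,k,m there is ℓ with the following property. If a set of at most m disjoint paths in a graph G has ℓ pairwise disjoint thick cells, then G has a K_{a,k} minor.*

*Proof.* Each cell, together with its subpaths, induces a window. We repeatedly pass to large subfamilies of these windows.

We may assume that the same indices are moving in every window. By the Erdős–Szekeres theorem, after reversing some paths, we may assume that all moving paths traverse the windows in the same order. Discarding alternate windows makes their moving subpaths vertex-disjoint. The paths with static indices avoid all remaining cells.

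The *type* of a window is the set of pairs (π,J) arising from its routings. Here π is the permutation of a routing, and J is the set of pairs of indices whose paths are joined by a path with no other vertex in that routing. We may assume that all windows have the same type.

Let Π be the group generated by these permutations. Let the edges of M be the images under Π of the pairs in the sets J. Then M controls every window.

If Theorem 7(iii) holds in sufficiently many windows, then k disjoint connected sets are adjacent to the same a static paths, and we have the minor. So we may assume that M satisfies (i) or (ii).

**Realizing edges of M.** Given e ∈ E(M), choose σ ∈ Π and (π,J) in the type with σ(e) ∈ J. In consecutive windows, use routings whose combined permutation is σ, then a routing giving (π,J), and then routings whose combined permutation is (πσ)⁻¹. This is possible because Π is finite. The total permutation is the identity, and the two paths indexed by e are joined by a path avoiding the others. Call this path a *rung*.

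Thus, given enough windows, we can realize any prescribed finite sequence of edges of M by internally disjoint rungs. Their ends are distinct and occur in the prescribed order along each moving path.

Place pebbles on some of the indices. A pebble follows its path, and may *slide* along a rung from a moving index to an unoccupied moving index. Pebbles on static indices keep their whole paths. The traces of different pebbles are disjoint paths. Two pebbles on adjacent indices can *meet*, meaning that we join their traces by a rung. Slides can be undone using later rungs.

It suffices to find a position in which one special pebble, on a moving index, can meet each of a other pebbles after suitable slides. We then carry out all these meetings k times over, and cut the trace of the special pebble into k subpaths. These subpaths and the a other traces give a K_{a,k} minor. The number of windows needed is bounded in terms of a, k and m.

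**Case (i).** Put the special pebble on the index of degree at least a, and the others on its neighbours.

**Case (ii).** Choose twins x_0,x′_0 ∈ A. Put the special pebble on x_0, leave x′_0 empty, and occupy all other indices of N[A]. There are at least a other pebbles.

To meet the pebble on p, take a shortest path x_0,…,x_h in M[A] ending at a neighbour of p. Consecutive vertices of this path are not twins. For g ≥ 1, choose a twin x′_g ∈ A of x_g. Suppose the special pebble is on x_g and x′_g is empty, where g < h. Perform the slides

x_{g+1} → x′_g, then x_g → x_{g+1}, then x′_{g+1} → x_g.

Now the special pebble is on x_{g+1} and x′_{g+1} is empty. The pebble on p has not moved, since p is not adjacent to x_g. After h such steps, the two pebbles can meet. ∎

## 6. Finding the cells

We now prove Theorem 1. Let G be (2a+1)-connected with no K_{a,k} minor, where we may assume k ≥ 3. We bound |V(G)| in terms of the tree-width, and then bound the tree-width.

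In any family of more than 2a+1 disjoint nonempty vertex sets of G, every nonempty subset of a member has at least 2a+1 neighbours. So the cells found in G below are automatically thick.

### 6.1. Bounded tree-width

We use the following result of Kawarabayashi, Norin, Thomas and Wollan [8, Lemma 3.1]; see also [6, Section 3].

> For all p,k,l,w, every sufficiently large p-connected graph of tree-width less than w has either a K_{p,k} minor or a path-decomposition with at least l bags and the following properties. No bag contains another. All intersections of consecutive bags have the same size q ≤ w. The first and last of these intersections are joined by q disjoint paths.

Take p = 2a+1, and divide the inner bags into blocks of 2w+1 consecutive bags. The union of a block has more than 2w vertices. Deleting the two bounding intersections therefore leaves a nonempty set, which is a cell of the q paths. These cells are pairwise disjoint. By Theorem 8, |V(G)| is bounded in terms of a, k and w.

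### 6.2. Two tools for large tree-width

For a ≤ 2, the graph K_{a,k} is planar, so G has bounded tree-width by [10]. Assume from now on that a ≥ 3.

**Lemma 9.** *If X is a sufficiently large vertex set, in terms of k, in a 3-connected graph Γ, then Γ has disjoint connected sets C,B_1,…,B_k such that each B_i meets X and has a neighbour in C.*

*Proof.* Choose Y ⊆ X maximal such that K = Γ−Y is connected and every vertex of Y has a neighbour in K. If |Y| ≥ k, take C = V(K). Otherwise, maximality implies that all but at most 2k vertices of X are cut vertices of K.

Fix a vertex o of K. For each such cut vertex x ≠ o, let D_x consist of x and the vertices it separates from o in K. These sets are connected, and any two are nested or disjoint. If X is large enough, there are k² disjoint ones or a chain D_1 ⊃ … ⊃ D_{2k²+1}.

Take the disjoint sets in the first case, and the sets D_{2i−1} ∖ D_{2i+1} in the second. We obtain k² disjoint connected sets meeting X. By 3-connectivity, each has a neighbour in Y. Some k of them have a common neighbour y, and we take C = {y}. ∎

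We also need the following part of the structure theorem of Diestel, Kawarabayashi, Müller and Wollan [3, Theorem 2], applied with their parameter β = 3.

> For every non-planar graph R there is α such that, for every r, the following holds for every R-minor-free graph G of sufficiently large tree-width. There is a set Θ of at most α vertices such that G−Θ is the edge-disjoint union of a graph G_0 and graphs called *vortices*. Vortices meet each other only in G_0. The vertices that a vortex shares with G_0 form its *society*.
>
> At most α vortices are *large*, and these are pairwise disjoint. The others are *small*. A small society has at most three vertices, and any two of them are joined in the vortex by a path with no other society vertex. Let G′_0 be obtained from G_0 by making every small society a clique. Then:
>
> **(S1)** G′_0 is embedded in a surface of Euler genus at most α. Each large society w_1,…,w_n lies, in this order, on the boundary of its own open disc, which is disjoint from G′_0 and from the other such discs.
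>
> **(S2)** Each large society lies in an open disc bounded by a cycle of G′_0, and these discs have disjoint closures. Moreover, G′_0 contains an r-wall avoiding the large societies.
>
> **(S3)** A large vortex V with society Ω = {w_1,…,w_n} has a path-decomposition (X_1,…,X_n) with X_i ∩ Ω = {w_{i−1},w_i}, where w_0 = w_1. The sets Z_i = (X_i ∩ X_{i+1}) ∖ Ω have a common size q ≤ α. There is a set ℒ of q disjoint Z_1–Z_{n−1} paths in V−Ω.
>
> **(S4)** For each such V, there is a w_1–w_n path P in the union of V and the small vortices. It avoids ℒ and meets G_0 exactly in w_1,…,w_n, in this order.

### 6.3. Bounding the tree-width

Suppose that there are graphs G as above with arbitrarily large tree-width. Apply the structure theorem with R = K_{a,k} and r tending to infinity. Below, *bounded* means bounded in terms of a and k, and *many* means a number tending to infinity with r.

**Exceptional vertices.** Call a vertex of G_0 *exceptional* if it has at least a−1 neighbours in Θ, or belongs to a small vortex that has a vertex outside G_0.

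There are boundedly many vertices of the first kind. Otherwise many of them have the same a−1 neighbours in Θ. Deleting these neighbours and applying Lemma 9 gives a K_{a,k} minor.

For the second kind, take a component of the small vortex minus its society. By connectivity, it has at least 2a−2 ≥ a neighbours in Θ. Fewer than k such components can be adjacent to the same a vertices. So the number of exceptional vertices is bounded.

Every edge of G′_0 that is not an edge of G has two exceptional ends. Every non-exceptional vertex of G_0 outside the large societies has degree at least a+3 ≥ 6 in G′_0.

**Euler's formula.** Many vertices of the wall have degree at least 7 in G′_0. Otherwise there would be arbitrarily large subwalls all of whose vertices are non-exceptional and of degree 6. Such a subwall is a subgraph of G, and each of its vertices has at least 2a−5 ≥ a−2 neighbours in Θ. It has a K_{2,s} minor with s arbitrarily large. Some k of the s branch sets have a−2 common neighbours in Θ, which gives a K_{a,k} minor.

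For a vertex w_i of a large society, let d(w_i) be its number of neighbours in G′_0 other than w_{i−1} and w_{i+1}. Inside each disc of (S1), add the missing edges w_iw_{i+1} and a new vertex adjacent to the whole society. Euler's formula for the resulting simple graph gives

$$\sum_{v\text{ in no large society}}\bigl(\deg_{G'_0}(v)-6\bigr)+\sum_{w\text{ in a large society}}\bigl(d(w)-2\bigr)\le 14\alpha .$$

The first sum tends to infinity with r. So some large vortex V has many society vertices with d(w_i) ≤ 1. Fix this vortex and the notation of (S3) and (S4). Choose many indices i with 2 ≤ i ≤ n−2, pairwise at distance at least 3, such that d(w_i) ≤ 1 and w_{i−1},w_i,w_{i+1} are non-exceptional.

**Intervals and bridges.** For 1 ≤ x ≤ y < n, put

F[x,y] = (X_{x+1} ∪ … ∪ X_y) ∖ (Z_x ∪ Z_y ∪ {w_x,w_y}).

The neighbours of this set in V lie in Z_x ∪ Z_y ∪ {w_x,w_y}. It meets each path of ℒ exactly in the interior of its Z_x–Z_y subpath. If w_x,…,w_y are non-exceptional, it meets P exactly in the interior of w_xPw_y. Indeed, the interior of each segment w_{h−1}Pw_h with x < h ≤ y then lies in V and avoids all intersections of consecutive bags, so it lies in X_h.

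A *bridge* is an edge w_xw_y of G′_0 with y ≥ x+2, or a component of G′_0−Ω with a neighbour in Ω. Its *attachments* are its ends or its neighbours in Ω, respectively.

One bridge, B*, contains the cycle enclosing Ω in (S2). All other bridges lie inside that cycle and meet no other large society. By planarity inside the cycle, two distinct bridges cannot have four distinct attachments that alternate along Ω.

For each chosen i, define an interval J_i. If d(w_i) = 0, let J_i = [i−1,i+1]. Otherwise let v_i be the neighbour counted by d(w_i), and let B_i be the unique bridge attached at w_i. In this case J_i is the smallest interval containing the indices of all attachments of B_i.

Either many of the J_i are pairwise disjoint, or many contain a common index.

**Case 1: many J_i are pairwise disjoint.** For J_i = [x,y], form F_i from F[x,y] by adding every component of G′_0−Ω that equals B_i or has an attachment w_h with x < h < y. Since bridges do not alternate, these components have all their attachments among w_x,…,w_y. The same holds for a bridge that is an edge with an end strictly between w_x and w_y.

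The sets F_i are nonempty and pairwise disjoint. Discard the boundedly many i for which y = n, or F_i contains B*, or F_i ∪ {w_x,w_y} contains an exceptional vertex. For the remaining i,

N_G(F_i) ⊆ Z_x ∪ Z_y ∪ {w_x,w_y} ∪ Θ.

So these sets are disjoint thick cells for ℒ, P and the one-vertex paths in Θ. This contradicts Theorem 8.

**Case 2: many J_i contain an index c.** By symmetry, assume that many of these have i ≤ c−2. Each corresponding B_i has an attachment of index at least c. Hence the vertices v_i all lie in one component of

(G′_0 ∪ w_cPw_n) − {w_1,…,w_{c−1}}.

Delete the boundedly many edges that are not in G. Some remaining component Y contains v_i for many i.

The subgraph Y is connected in G. It avoids Θ, ℒ, the path w_1Pw_{c−1} and the sets F[i−1,i+1] for these i. The only neighbour of F[i−1,i+1] in Y is v_i. Contract Y to a vertex y. This does not change the number of neighbours of any subset of F[i−1,i+1].

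In the contracted graph, these sets are disjoint thick cells for ℒ, the path w_1Pw_{c−1}, and the one-vertex paths in Θ ∪ {y}. Theorem 8 gives a K_{a,k} minor, a contradiction.

Thus the tree-width of G is bounded in terms of a and k. By Section 6.1, so is |V(G)|. This proves Theorem 1. ∎

## References

1. T. Böhme, J. Maharry and B. Mohar, K_{a,k} minors in graphs of bounded tree-width, *J. Combin. Theory Ser. B* 86 (2002), 133–147.
2. T. Böhme, K. Kawarabayashi, J. Maharry and B. Mohar, Linear connectivity forces large complete bipartite minors, *J. Combin. Theory Ser. B* 99 (2009), 557–582.
3. R. Diestel, K. Kawarabayashi, T. Müller and P. Wollan, On the excluded minor structure theorem for graphs of large tree-width, *J. Combin. Theory Ser. B* 102 (2012), 1189–1210; arXiv:0910.0946.
4. X. Du, Y. Li, S. Xie and X. Yu, Linkages and removable paths avoiding vertices, *J. Combin. Theory Ser. B* (2024).
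5. C. Erginsoy, Large seven-connected graphs with no K_7 minor are two-apex, arXiv:2612.07532.
6. J.-O. Fröhlich, K. Kawarabayashi, T. Müller, J. Pott and P. Wollan, Linkages in large graphs of bounded tree-width, arXiv:1402.5549.
7. J.-O. Fröhlich and T. Müller, Linear connectivity forces large complete bipartite minors: the patch for the large tree-width case, arXiv:0906.2568.
8. K. Kawarabayashi, S. Norin, R. Thomas and P. Wollan, K_6 minors in 6-connected graphs of bounded tree-width, *J. Combin. Theory Ser. B* 136 (2019), 1–32.
9. S. Norin and R. Thomas, Non-planar extensions of subdivisions of planar graphs, *J. Combin. Theory Ser. B* 121 (2016), 326–366; corrected version arXiv:1402.1999v3.
10. N. Robertson and P. D. Seymour, Graph minors. V. Excluding a planar graph, *J. Combin. Theory Ser. B* 41 (1986), 92–114.
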